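\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\TCh}{TCh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
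\newtheorem{corollary}[theorem]{Corollary}

\title{Cohen-Lenstra heuristics for all curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the class group of a curve chosen at random from all curves of genus $g$ over $\F_q$ follows the Cohen-Lenstra distribution, at primes not dividing $q(q-1)$, as soon as $g\to\infty$ and $q/g^2\to\infty$. In the same range we prove the analogs of two predictions of Wood: the difference of two rational points is a uniform element of the class group, and the class group is independent of the normalized point counts of the curve. We also find the non-abelian moments for all finite groups of order prime to $q$, including the corrections from roots of unity. The main ingredient is a bound $D^{i+1}i!$, uniform in the genus, for the $i$th Betti number of the moduli space of unramified $G$-covers of curves.
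\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be an odd prime. The measure of Cohen and Lenstra \cite{CL} gives a finite abelian $\ell$-group $A$ the mass
$$
\mu_{CL}(A)=\frac{1}{|\Aut(A)|}\prod_{i\geq 1}(1-\ell^{-i}).
$$
Since the work of Friedman and Washington \cite{FW}, it has been the expected law of the Sylow subgroup $\Pic^0(C)_\ell$ of the class group of a random curve $C$ of large genus over $\F_q$. One has to assume $\ell\nmid q(q-1)$.

Wood \cite{Wood}, building on a conjecture of Bhargava, refined this expectation in two ways for hyperelliptic curves. First, the difference of the two points in a split fiber should be a uniform element of the class group. Thus the class group with this element should be isomorphic to a pointed group $(A,a)$ with probability
$$
\mu(A,a)=\frac{1}{|A|\,|\Aut(A,a)|}\prod_{i\geq 1}(1-\ell^{-i}).
$$
Second, local conditions should have no effect on the distribution. In particular the number of points of $C$ should have none, although points of $C$ produce elements of $\Pic^0(C)$.

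The evidence in large genus concerns covers of a fixed curve with bounded degree. It rests on homological stability for Hurwitz spaces, due to Ellenberg, Venkatesh, and Westerland \cite{EVW}, and on the computation of the stable homology by Landesman and Levy \cite{LL}. See \cite{Ell} for a survey. Such covers fill only a thin part of the moduli space $\cM_g$. For the family of all curves, Achter \cite{Ach} found the distribution when $q\to\infty$ with $g$ fixed. Letting $g$ grow is harder than for Hurwitz spaces, because the Betti numbers of $\cM_g$ grow faster than exponentially \cite{HZ}. In this paper we treat the family of all curves in the range $q/g^2\to\infty$.

For $u\geq 0$, a \emph{random curve with $u+1$ points} is a tuple $(C,P_0,\dots,P_u)$, where $C$ is a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$ and the $P_i\in C(\F_q)$ are distinct. Each isomorphism class has probability inversely proportional to its number of automorphisms. We write $\E$ for the expectation. We record the point counts of $C$ by
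$$
t_k=\frac{q^k+1-\#C(\F_{q^k})}{q^{k/2}}.
$$
Let $Z_1,Z_2,\dots$ be independent normal variables, where $Z_k$ has variance $k$, and has mean $0$ for odd $k$ and $-1$ for even $k$.

\begin{theorem}[Pointed distribution]\label{T:dist}
Let $(g,q)$ run through a sequence with $g\to\infty$, $q/g^2\to\infty$, and $\ell\nmid q(q-1)$. Let $(C,P_0,P_1)$ be a random curve with two points. For every pointed finite abelian $\ell$-group $(A,a)$ and every open box $I\subset\R^k$,
$$
\Prob\bigl((\Pic^0(C)_\ell,P_1-P_0)\simeq(A,a)\text{ and }(t_1,\dots,t_k)\in I\bigr)\longrightarrow\mu(A,a)\Prob\bigl((Z_1,\dots,Z_k)\in I\bigr).
$$
\end{theorem}

In particular, $\Pic^0(C)_\ell$ has limiting law $\mu_{CL}$ for a random $C\in\cM_g(\F_q)$ in this range (Corollary~\ref{C:unpointed}).

We deduce Theorem~\ref{T:dist} from a computation of moments, which is valid for non-abelian groups as well. Let $\Pi$ be the Galois group of the maximal unramified extension of $\F_q(C)$ in which $P_0$ splits completely. Class field theory identifies $\Pi^{ab}$ with $\Pic^0(C)$, and takes $\Frob_{P_i}$ to $P_i-P_0$. For a finite group $G$ and a tuple $c=(c_1,\dots,c_u)$ of conjugacy classes of $G$, let $\Sur_c(\Pi,G)$ be the set of continuous surjections $\Pi\to G$ that send $\Frob_{P_i}$ into $c_i$ for every $i\geq 1$.

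\begin{theorem}[Moments]\label{T:mom}
Fix $G$ and $c$ as above and a polynomial $f$ in $k$ variables. There is a constant $B$ such that, for all $g\geq B$ and all $q\geq Bg^2$ prime to $|G|$,
$$
\E\bigl(|\Sur_c(\Pi,G)|\,f(t_1,\dots,t_k)\bigr)=|H_2(G,\Z)[q-1]|\,\prod_{i=1}^u\frac{|c_i|}{|G|}\cdot\E f(Z_1,\dots,Z_k)+O(q^{-1/2}).
$$
The implied constant does not depend on $g$ or $q$.
\end{theorem}

For abelian groups, the independence from point counts holds with an error far smaller than any fixed power of $q$. In this case $c$ is a tuple of elements of the group, and $H_2(A,\Z)=\wedge^2A$.

\begin{theorem}[Abelian moments]\label{T:ab}
Fix a finite abelian group $A$, a tuple $c\in A^u$, and a polynomial $f$. There is a constant $B$ such that, for all $g\geq B$ and all $q\geq Bg^2$ prime to $|A|$,
$$
\left|\E\bigl(|\Sur_c(\Pi,A)|\,f(t_1,\dots,t_k)\bigr)-\frac{|(\wedge^2A)[q-1]|}{|A|^u}\,\E f(t_1,\dots,t_k)\right|\leq\left(\frac{Bg^2}{q}\right)^{g/B}.
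$$
\end{theorem}

We prove these theorems by counting points on the stack $\cH_{G,g,b}$ of connected unramified $G$-covers of $b$-pointed genus $g$ curves, with a point chosen above each marked point. The following estimate controls the error.

\begin{theorem}[Betti numbers]\label{T:betti}
For every finite group $G$ and every $b\geq 1$ there is a constant $D$ such that, for all $g\geq 2$ and $i\geq 0$,
$$
\dim H^i(\cH_{G,g,b}(\C),\Q)\leq D^{i+1}\,i!.
$$
\end{theorem}

By \cite{HZ}, the factor $i!$ cannot be omitted, even for trivial $G$. Cohomology of degree $i$ enters the trace formula with a factor $q^{-i/2}$, and only degrees $i=O(g)$ occur. This is the source of the condition $q\geq Bg^2$.

The closest earlier result is that of Achter, Erman, Kedlaya, Wood, and Zureick-Brown \cite{AEKWZ}, who found the moments of $\#C(\F_q)$ over $\cM_g$ when $q>g^K$ with $K>144$. They combine Harer stability with a bound for the total Betti number. Applied to covers, with the stability theorems of Putman \cite{Put1}, that method would require an exponent $K$ growing with $G$. A distribution needs all the moments, so it matters that our exponent is the same for every $G$. We obtain it by estimating each degree separately, for arbitrary local systems (Proposition~\ref{P:any}).

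Several ideas in the proof come from elsewhere. Turning stability and an unstable bound into a uniform bound is the strategy of \cite{EVW}, and detecting pointed surjections by a twisted Frobenius follows \cite{Wood}. The stability theorem we need was proved by Putman \cite{Put1} for one boundary component, and for several when $G$ is abelian. We include a proof for all finite $G$ and any number of boundary components. It uses his idea of discarding handles on which the cover is trivial, a connectivity theorem of Hatcher and Vogtmann \cite{HV}, and a pigeonhole argument of Dunfield and Thurston \cite{DT}. Theorem~\ref{T:ab} also uses Putman's theorem on level subgroups \cite{Put2}.

We do not prove the conjectures of \cite{Wood} themselves, which concern quadratic extensions of a fixed global field, and we prove nothing about $\cM_g$ for fixed $q$.

\subsection{Outline of the paper}
Section~\ref{S:any} bounds the homology of mapping class groups with arbitrary coefficients. Section~\ref{S:stab} proves stability and deduces Theorem~\ref{T:betti}. Theorems~\ref{T:mom} and~\ref{T:dist} and their corollaries are proved in Section~\ref{S:curves}, and Theorem~\ref{T:ab} in Section~\ref{S:ab}. Section~\ref{S:cons} gives a consequence for torsion points of Jacobians and comments on the range of $q$.

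\subsection{Notation}
We write $S_{g,b}$ for a compact connected oriented surface of genus $g$ with $b\geq1$ boundary components. The mapping class group of such a surface $S$, fixing the boundary pointwise, is $\Gamma(S)$ or $\Gamma_{g,b}$. The pure mapping class group of a closed surface with $b$ marked points is $\Gamma_g^b$. It is the orbifold fundamental group of $\cM_{g,b}(\C)$, and has the same cohomology with coefficients in any representation. Representations of these groups are finite dimensional over $\Q$. We refer to \cite{FM} for the Birman sequences and for cutting surfaces along arcs and curves.

\section{Mapping class groups with arbitrary coefficients}\label{S:any}

\begin{proposition}\label{P:any}
Let $B_0=4\cdot 9^6$. For all $g\geq0$, $b\geq 1$, and $i\geq0$, and every representation $W$ of $\Gamma_{g,b}$,
$$
\dim H_i(\Gamma_{g,b},W)\leq 4^{b-1}B_0^{\,g}\,(2g+b)^i\dim W.
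$$
\end{proposition}

Fix a real number $N\geq 1$. For a group $\Lambda$, put
$$
\beta_i(\Lambda)=\sup_{W\neq0}\frac{\dim H_i(\Lambda,W)}{\dim W},\qquad\beta(\Lambda)=\sum_{i\geq0}\beta_i(\Lambda)N^{-i}.
$$
For an extension $1\to\Lambda'\to\Lambda\to\Lambda''\to1$, the Hochschild-Serre spectral sequence gives $\beta_i(\Lambda)\leq\sum_j\beta_j(\Lambda')\beta_{i-j}(\Lambda'')$. Hence $\beta(\Lambda)\leq\beta(\Lambda')\beta(\Lambda'')$. A free group of rank at most $N$ has $\beta\leq 2$. For $b\geq2$, the kernel of $\Gamma_{g,b}\to\Gamma_{g,b-1}$ is the fundamental group of the unit tangent bundle of $S_{g,b-1}$, which is the product of $\Z$ and a free group of rank $2g+b-2$. Therefore
\begin{equation}\label{E:bdry}
\beta(\Gamma_{g,b})\leq4^{b-1}\beta(\Gamma_{g,1})\qquad\text{if }2g+b\leq N.
\end{equation}

In high degrees we simply count cells.

\begin{lemma}\label{L:crude}
For $g\geq1$ we have $\sum_i\beta_i(\Gamma_{g,1})\leq 2\cdot9^{6g-2}(4g)^{2g-1}$.
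\end{lemma}

\begin{proof}
The oriented orbifold $\cM_{g,1}(\C)\times\R_{>0}$ is stratified by quotients of open cells by finite groups. The strata are indexed by the ribbon graphs of genus $g$ with one boundary cycle and all valences at least $3$ \cite{Har86}. Each stratum contributes at most $\dim W$, in a degree that does not depend on $W$, to the compactly supported cohomology of a local system $W$. By Poincar\'e duality, $\sum_i\beta_i(\Gamma_g^1)$ is at most the number of these graphs.

Such a graph has $e\leq6g-3$ edges, of which $2g$ lie outside a given spanning tree. Walk around the tree, and record each step as the first traversal of a tree edge, the second traversal of a tree edge, or the passing of one of the $4g$ other half-edges. This gives a word of length $2e$ in three letters. The word and the pairing of the $4g$ half-edges determine the graph. So there are at most $\sum_{e\leq 6g-3}9^e\,(4g-1)!!\leq9^{6g-2}(4g)^{2g-1}$ graphs. Finally, $\Gamma_{g,1}$ is an extension of $\Gamma^1_g$ by $\Z$.
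\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:any}]
We show by induction on $g$ that $\beta(\Gamma_{g,1})\leq B_0^{\,g}$ whenever $2g\leq N$. The proposition then follows from \eqref{E:bdry} with $N=2g+b$. The group $\Gamma_{0,1}$ is trivial, so let $g\geq1$. Lemma~\ref{L:crude} gives
\begin{equation}\label{E:high}
\sum_{i\geq2g-1}\beta_i(\Gamma_{g,1})N^{-i}\leq2\cdot 9^{6g-2}\,2^{2g-1}\leq\tfrac12B_0^{\,g}.
\end{equation}

For the other degrees, choose two points $x_0,x_1$ of $\partial S_{g,1}$. Consider the simplicial complex whose simplices are the isotopy classes of systems of arcs from $x_0$ to $x_1$ with disjoint interiors and connected complement. Harer proved that it is $(2g-2)$-connected (\cite[Theorem 1.4]{Har85}, see also \cite[Section 4]{Wahl}).

Let $\sigma$ be a system of $m$ arcs. Cutting along $\sigma$ gives a surface $S_{g',b'}$ with
$$
2g'+b'=2g+1-m,\qquad1\leq b'\leq m+1.
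$$
In particular $m\leq2g$ and $g'\leq g-m/2$. The arcs are ordered at $x_0$ and at $x_1$, and mapping classes preserve both orders. So the stabilizer of $\sigma$ fixes each arc and is isomorphic to $\Gamma_{g',b'}$. The permutation comparing the two orders determines the boundary of the cut surface, with its gluing pattern, and hence also $g'$. By the classification of surfaces, it determines the orbit of $\sigma$. There are thus at most $m!\leq N^{m-1}$ orbits of simplices of dimension $m-1$.

For $i\leq2g-2$, the spectral sequence of the action bounds $\beta_i(\Gamma_{g,1})$ by the sum, over orbits, of $\beta_{i-m+1}(\Gamma_{g',b'})$. Using \eqref{E:bdry} and the induction hypothesis, we obtain
$$
\sum_{i\leq2g-2}\beta_i(\Gamma_{g,1})N^{-i}\leq\sum_{m=1}^{2g}\frac{m!}{N^{m-1}}\,4^mB_0^{\,g-m/2}\leq B_0^{\,g}\sum_{m\geq1}\left(\frac4{\sqrt{B_0}}\right)^m\leq\tfrac12B_0^{\,g}.
$$
Adding \eqref{E:high} completes the induction.
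\end{proof}

\section{Homological stability for unramified covers}\label{S:stab}

Fix a finite group $G$, and put $h=|G|^2$ and $\kappa=h+2$. A \emph{bundle} will mean a principal $G$-bundle. Let $\cT(S)$ be the set of isomorphism classes of bundles on $S$ with a trivialization over $\partial S$. The group $\Gamma_{g,b}$ acts on $W_{g,b}:=\Q[\cT(S_{g,b})]$, and
\begin{equation}\label{E:dimW}
\dim W_{g,b}\leq|G|^{2g+b-1}.
\end{equation}
Collapsing each boundary circle identifies $\cT(S_{g,b})$ with the set of classes of bundles on the closed surface trivialized at $b$ points. So the action factors through $\Gamma_g^b$.

Take the boundary connected sum with a one-holed torus, and extend bundles trivially over the torus. This defines the \emph{stabilization map}
$$
s:H_j(\Gamma_{g-1,b},W_{g-1,b})\to H_j(\Gamma_{g,b},W_{g,b}).
$$

\begin{proposition}\label{P:stab}
The map $s$ is an isomorphism when $g\geq\kappa(j+2)$.
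\end{proposition}

\subsection{Tethered chains}
We recall the definitions of \cite{HV}. A \emph{chain} in $S$ is an ordered pair of simple closed curves that meet transversally in one point, with an orientation of the second curve. Let $J$ be a nonempty finite union of disjoint open intervals in $\partial S$. A \emph{tether} for a chain is an embedded arc from $J$ to the positive side of the second curve, otherwise disjoint from the chain and from $\partial S$. The simplices of the complex $\TCh(S,J)$ are the isotopy classes of systems of disjoint tethered chains. If $S$ has genus $g$, then $\TCh(S,J)$ is $(g-3)/2$-connected \cite[Theorem 6.5]{HV}.

For a simplex $\sigma$ with $|\sigma|=m$ vertices, let $S_\sigma$ be the complement of a regular neighborhood of $\sigma$. It has genus $g-m$, and as many boundary components as $S$. When $J$ is one interval, the tethers order the vertices of $\sigma$. In that case $\Gamma(S)$ is transitive on the simplices with $m$ vertices, and the stabilizer of $\sigma$ is $\Gamma(S_\sigma)$.

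\begin{lemma}[cf.\ \cite{DT}]\label{L:pigeon}
Every bundle on a surface of genus at least $h$ is trivial over some chain.
\end{lemma}

\begin{proof}
Suppose we are given $|G|$ disjoint chains $(\alpha_i,\alpha_i')$. Join the $\alpha'_i$ to a base point by disjoint arcs that avoid the $\alpha_i$, and number the chains in the order in which these arcs leave the base point. With suitable orientations we get loops $x_i$ such that, for $i\leq j$, the product $x_ix_{i+1}\cdots x_j$ is represented by a band sum of $\alpha_i',\dots,\alpha'_j$. This is a simple closed curve meeting $\alpha_i$ once. Two of the $|G|+1$ products $1,x_1,x_1x_2,\dots$ have the same monodromy. So for some $i$ there is a curve with trivial monodromy that forms a chain with $\alpha_i$.

Apply this observation inside each of $|G|$ disjoint subsurfaces of genus $|G|$. We get $|G|$ disjoint chains, each containing a curve with trivial monodromy. Now apply it again, with those curves as the $\alpha_i$.
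\end{proof}

Fix one interval $J\subset\partial S$ and a bundle $E$ on $S$. Let $Y(S,E)$ be the full subcomplex of $\TCh(S,J)$ on the tethered chains over which $E$ is trivial. Reduced homology is taken with rational coefficients, and $\widetilde H_{-1}(\emptyset)=\Q$.

\begin{lemma}\label{L:conn}
If $k\geq-1$ and $S$ has genus $g\geq\kappa(k+2)$, then $\widetilde H_k(Y(S,E))=0$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=-1$ being Lemma~\ref{L:pigeon}. Let $k\geq0$. Let $J'$ be a second interval on the boundary circle containing $J$, with closure disjoint from that of $J$. We first prove the following claim.

\smallskip
\emph{If $S$ has genus $g\geq\kappa(k+1)+2$, then $\widetilde H_k(Y(S,E))$ is spanned by the images of the groups $\widetilde H_k(Y(S_t,E))$, where $t$ runs over the vertices of $\TCh(S,J')$.}
\smallskip

Let $X$ be the full subcomplex of $\TCh(S,J\cup J')$ on the vertices of $Y(S,E)$ and the vertices of $\TCh(S,J')$. Filter its augmented chain complex by the number of vertices of the first kind, or by the number of the second kind. This gives two spectral sequences converging to $\widetilde H_{m+j}(X)$,
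$$
{}'E^1_{m,j}=\bigoplus_{\substack{\sigma\in Y(S,E)\\|\sigma|=m}}\widetilde H_j(\TCh(S_\sigma,J')),\qquad
{}''E^1_{m,j}=\bigoplus_{\substack{\sigma\in\TCh(S,J')\\|\sigma|=m}}\widetilde H_j(Y(S_\sigma,E)),
$$
where $m\geq0$ and $j\geq-1$. Since $g\geq2k+3$, we have $k-m\leq(g-m-3)/2$ for every $m\geq 0$. The first sequence therefore shows that $\widetilde H_k(X)=0$. In the second sequence, the induction hypothesis gives ${}''E^1_{m,k-m+1}=0$ for $m\geq2$, because $g-m\geq\kappa(k-m+3)$. So ${}''E^1_{1,k}\to{}''E^1_{0,k}$ is surjective, which is the claim.

Now suppose $g\geq\kappa(k+2)$. We can apply the claim $h$ times in succession. After each step, we choose the next interval $J'$ inside the boundary arc that was just created. We find that $\widetilde H_k(Y(S,E))$ is spanned by the images of groups $\widetilde H_k(Y(S',E))$, where $S$ is a boundary connected sum of $S'$ with a surface $T\simeq S_{h,1}$ and $J\subset\partial S'$.

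By Lemma~\ref{L:pigeon}, the bundle $E$ is trivial over a chain in $T$. Give this chain a tether that runs through $T$ to $T\cap\partial S$, and then through a thin collar of $\partial S$ to the first end of $J$ that it reaches. Every simplex of $Y(S',E)$ has a representative disjoint from this tethered chain. So $Y(S',E)$ maps into the star of a vertex of $Y(S,E)$, and the induced map on reduced homology is zero.
\end{proof}

\subsection{Proof of Proposition~\ref{P:stab}}
Let $S=S_{g,b}$. Form the direct sum, over $E\in\cT(S)$, of the augmented chain complexes of the $Y(S,E)$, and grade it by the number $m\geq0$ of vertices. This is a complex $K_\bullet$ of $\Gamma(S)$-modules. By Lemma~\ref{L:conn}, it is exact in degrees $m\leq g/\kappa-1$.

If $E$ is trivial over the chains of a simplex $\sigma$, then its boundary trivialization extends uniquely over a regular neighborhood of $\sigma$. The set of such $E$ is therefore $\cT(S_\sigma)$, and $K_m$ is induced from the $\Gamma(S_\sigma)$-module $\Q[\cT(S_\sigma)]$. By Shapiro's lemma we get a spectral sequence
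$$
E^1_{m,j}=H_j(\Gamma_{g-m,b},W_{g-m,b}),\qquad E^\infty_{m,j}=0\ \text{ for }m+j\leq g/\kappa-1.
$$

The differential $d^1$ on $E^1_{m,j}$ is an alternating sum of $m$ face maps, one of which is $s$. Let $T\simeq S_{m,1}$ be a regular neighborhood of the union of $\sigma$ and a segment of $J$ containing the ends of its tethers. Any face of $\sigma$ can be moved to any other by a mapping class supported in $T$. Such a class commutes with the stabilizer of $\sigma$, whose elements can be supported outside $T$. It also fixes every $E\in\cT(S_\sigma)$, since $E$ is trivialized over $T\cup\partial S$. So all the face maps agree on homology. Thus $d^1=s$ for odd $m$, and $d^1=0$ for even $m$.

We now use induction on $j$. Let $g\geq\kappa(j+2)$. The cokernel and kernel of $s$ are $E^2_{0,j}$ and $E^2_{1,j}$, and both positions vanish at $E^\infty$. The differentials $d^r$ with $r\geq2$ that reach them start at the positions $(r,j-r+1)$ and $(r+1,j-r+1)$. The $E^2$ terms there are kernels or cokernels of stabilization maps in degree $j-r+1$, with target of genus at least $g-r-1$. As $\kappa\geq3$, we have $g-r-1\geq\kappa(j-r+3)$. These terms therefore vanish by induction, and $E^2_{0,j}=E^2_{1,j}=0$. \qed

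\subsection{Uniform bounds}
Let $V$ be the first rational cohomology group of the closed surface of genus $g$. The next lemma replaces boundary circles by marked points and inserts tensor powers of $V$.

\begin{lemma}\label{L:tensor}
Let $g\geq2$ and $n\geq0$. Let $U$ be a representation of $\Gamma_g^b$, and pull it back to $\Gamma_{g,b'}$ for each $b'\geq b$. Then
$$
\dim H^i(\Gamma_g^b,U\otimes V^{\otimes n})\leq(b+n)^n(i+n+1)^{b+n}\max_{\substack{b\leq b'\leq b+n\\ j\leq i+n}}\dim H^j(\Gamma_{g,b'},U).
$$
\end{lemma}

\begin{proof}
Let $\mathcal C^n$ be the $n$th fiber power of the universal curve over $\cM_{g,b}(\C)$. It is smooth and projective over the base, so its Leray spectral sequence degenerates. By the K\"unneth formula, the left side is at most $\dim H^{i+n}(\mathcal C^n,U)$.

Stratify $\mathcal C^n$ according to which of the $b+n$ points coincide. There are at most $(b+n)^n$ strata, and each is a copy of some $\cM_{g,b'}(\C)$ with $b\leq b'\leq b+n$. By the Gysin sequences, a stratum of complex codimension $e$ contributes at most $\dim H^{i+n-2e}(\Gamma_g^{b'},U)$.

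Finally, $\Gamma_{g,b'}$ is obtained from $\Gamma_g^{b'}$ by $b'$ central extensions by $\Z$. For one such extension $\widetilde\Lambda\to\Lambda$, we have $\dim H^j(\Lambda,U)\leq\dim H^j(\widetilde\Lambda,U)+\dim H^{j-2}(\Lambda,U)$. So each extension costs a factor of at most $i+n+1$ in the maximum over $j\leq i+n$.
\end{proof}

\begin{proposition}\label{P:uniform}
There is a constant $D=D(G,b,n)$ such that, for all $g\geq2$ and $i\geq0$,
$$
\dim H^i(\Gamma^b_g,W_{g,b}\otimes V^{\otimes n})\leq D^{i+1}\,i!.
$$
\end{proposition}

\begin{proof}
By Proposition~\ref{P:stab}, the group $H_j(\Gamma_{g,b'},W_{g,b'})$ is isomorphic to the corresponding group in some genus $g'\leq\kappa(j+2)$. By Proposition~\ref{P:any} and \eqref{E:dimW}, its dimension is at most
$$
4^{b'-1}B_0^{\,g'}|G|^{2g'+b'-1}(2g'+b')^j\leq D_1^{\,j+1}j!,
$$
where $D_1$ depends only on $G$ and $b'$. Here we used $(j+1)^j\leq e^{j+1}j!$. Permutation representations are self-dual, so the same bound holds for cohomology.

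Forgetting trivializations is a surjection $\cT(S_{g,b'})\to\cT(S_{g,b})$ for $b'\geq b$. Hence $W_{g,b}$ is a direct summand of $W_{g,b'}$ as a representation of $\Gamma_{g,b'}$. Now apply Lemma~\ref{L:tensor} and the inequality $(i+n)!\leq2^{i+n}n!\,i!$.
\end{proof}

The cover $\cH_{G,g,b}(\C)\to\cM_{g,b}(\C)$ corresponds to the invariant subset of connected bundles in $\cT(S_{g,b})$. So Theorem~\ref{T:betti} follows from the case $n=0$.

\section{Theorems for random curves}\label{S:curves}

\subsection{Notation}
Let $b=u+1$, let $g\geq2$, and let $d=3g-3+b$. Write $\cM=\cM_{g,b}$ and $\cH=\cH_{G,g,b}$, both over $\Z[1/|G|]$. Thus $\cH$ classifies pointed curves $(C,P_0,\dots,P_u)$ together with a geometrically connected $G$-torsor $Y\to C$ and points $y_i\in Y$ above the $P_i$. These additional data have no automorphisms over $C$, and $\pi:\cH\to\cM$ is finite \'etale (see \cite[Section 5]{DM}). The group $G^u$ acts on $\cH$ over $\cM$ by moving $y_1,\dots,y_u$.

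Let $q$ be prime to $|G|$, and choose a prime $\lambda\nmid q$. Let $\cW=\pi_*\Q_\lambda$, and let $\cV$ be the lisse sheaf on $\cM$ whose stalks are the groups $H^1(C_{\bar\F_q},\Q_\lambda)$. We write $F$ for Frobenius, so that $\Tr(F^k\mid\cV_x)=q^{k/2}t_k$ for $x\in\cM(\F_q)$. Put
$$
z(c)=\prod_{i=1}^u\frac{|G|}{|c_i|},\qquad w=|H_2(G,\Z)[q-1]|.
$$

\subsection{Counting pointed surjections}

\begin{lemma}\label{L:trace}
There is an element $\gamma\in G^u$ such that, for every $x=(C,P_0,\dots,P_u)\in\cM(\F_q)$,
$$
\Tr(\gamma F\mid\cW_x)=z(c)\,|\Sur_c(\Pi,G)|.
$$
\end{lemma}

\begin{proof}
A surjection $\Pi\to G$ is the same as an isomorphism class of pairs $(Y,y_0)$ over $\F_q$, where $Y$ is a connected $G$-torsor and $y_0$ is a rational point above $P_0$. Such a $Y$ is geometrically connected. Pairs $(Y,y_0)$ have no automorphisms, so these are exactly the pairs over $\bar\F_q$ whose class is fixed by Frobenius.

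Choose $\gamma_i\in c_i$. For a given $(Y,y_0)$, consider the geometric points $y_i$ above $P_i$ that Frobenius sends to $y_i\gamma_i$. There are none unless $\Frob_{P_i}$ maps into $c_i$. If it does, they form an orbit of the centralizer of $\gamma_i$, which has order $|G|/|c_i|$. So Frobenius followed by $(\gamma_1^{-1},\dots,\gamma_u^{-1})$ has $z(c)|\Sur_c(\Pi,G)|$ fixed points on the geometric fiber of $\pi$ at $x$. This number is the required trace.
\end{proof}

\subsection{Properties of the stack of covers}

\begin{lemma}\label{L:compare}
For all $i,n\geq0$,
$$
\dim H_c^{2d-i}(\cM_{\bar\F_q},\cW\otimes\cV^{\otimes n})=\dim H^i(\cH(\C),V^{\otimes n})\leq D^{i+1}\,i!,
$$
with $D$ as in Proposition~\ref{P:uniform}.
\end{lemma}

\begin{proof}
The stack $\cM$ is the complement of a relative normal crossings divisor in the smooth proper stack $\overline{\cM}_{g,b}$ \cite{DM,Kn}. The sheaf $\cW\otimes\cV^{\otimes n}$ is lisse on $\cM$ over $\Z[1/(\lambda|G|)]$. It is tamely ramified along the boundary by Abhyankar's lemma, since the generic points of the boundary have characteristic $0$. Its extension by zero is therefore locally acyclic over the base \cite[Expos\'e XIII, 2.1.11]{SGA7}. That statement is \'etale local, so it applies to $\overline{\cM}_{g,b}$. By proper base change, the compactly supported cohomology groups over $\bar\F_q$ and over $\C$ have the same dimension. Comparison with singular cohomology and Poincar\'e duality give the equality, and Proposition~\ref{P:uniform} gives the bound.
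\end{proof}

\begin{lemma}\label{L:comp}
If $g$ is sufficiently large in terms of $G$, then $\cH_{\bar\F_q}$ has $|H_2(G,\Z)|$ connected components. The group $G^u$ fixes all of them, and Frobenius fixes exactly $w$ of them.
\end{lemma}

\begin{proof}
First work over $\C$. Pushing $P_i$ around loops moves $y_i$ transitively in its fiber and leaves the remaining data unchanged. So the components are the mapping class group orbits of connected bundles on the closed surface. A bundle has an invariant in $H_2(G,\Z)$, the image of the fundamental class. Livingston proved that every class occurs, and that two connected bundles with the same invariant become equivalent after adding handles on which they are trivial (\cite{Liv}, see also \cite[Section 6]{DT}). By Proposition~\ref{P:stab} with $j=0$, adding such a handle is a bijection on orbits for large $g$. So for large $g$ the invariant identifies the set of components with $H_2(G,\Z)$.

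Let $m=|G|$. A torsor $Y\to C$ over an algebraically closed field gives a pullback map
$$
H^2(G,\Z/m)\to H^2(C,\Z/m)=(\Z/m)(-1).
$$
This defines a $G^u$-invariant morphism from $\cH$ to $\Hom(H^2(G,\Z/m),(\Z/m)(-1))$, which is a finite \'etale scheme over $\Z[1/m]$. Since $m$ kills $H_2(G,\Z)$, the universal coefficient theorem embeds $H_2(G,\Z)(-1)$ in this scheme. Over $\C$ our morphism is the invariant above, so its image is this subscheme.

Over $\Z[1/m,\zeta_m]$, the preimage of each element of $H_2(G,\Z)(-1)$ is a nonempty finite \'etale cover of $\cM$. It is thus nonempty over $\bar\F_q$. By Lemma~\ref{L:compare} with $i=n=0$, the number of components over $\bar\F_q$ is the same as over $\C$. So these components are in Galois-equivariant bijection with $H_2(G,\Z)(-1)$, on which Frobenius is multiplication by $q^{\pm1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:mom}}
By linearity, we may assume that $f(t_1,\dots,t_k)=t_{k_1}\cdots t_{k_r}$. Put $n=k_1+\dots+k_r$ and $\cF=\cW\otimes\cV^{\otimes n}$. Let $\tau$ be a permutation of the $n$ tensor factors with cycle lengths $k_1,\dots,k_r$. Then $\theta=\gamma\otimes\tau$ is an automorphism of $\cF$ of finite order that commutes with $F$. By Lemma~\ref{L:trace},
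$$
\Tr(\theta F\mid\cF_x)=z(c)\,q^{n/2}\,|\Sur_c(\Pi,G)|\,t_{k_1}\cdots t_{k_r}.
$$
The trace formula for stacks \cite{Beh} gives
\begin{equation}\label{E:GL}
\sum_{x\in\cM(\F_q)}\frac{\Tr(\theta F\mid\cF_x)}{|\Aut(x)|}=\sum_{i=0}^{2d}(-1)^i\Tr\bigl(\theta F\mid H_c^{2d-i}(\cM_{\bar\F_q},\cF)\bigr).
\end{equation}

The sheaf $\cF$ is pure of weight $n$. Deligne's bound \cite{Del} applies to $\cM_{\F_q}$, since it has a finite \'etale Galois cover by a scheme. Together with Lemma~\ref{L:compare}, it shows that the $i$th term of \eqref{E:GL} has absolute value at most
$$
q^{d+n/2}\cdot D^{i+1}\,i!\,q^{-i/2}.
$$
The ratio of two consecutive such bounds is at most $2dD/\sqrt q$. This is at most $1/2$ when $q\geq Bg^2$ and $B$ is large. So the terms with $i\geq1$ contribute at most $2D^2q^{d+n/2-1/2}$ in total.

The group $H_c^{2d}$ is the direct sum, over the components of $\cH_{\bar\F_q}$, of the coinvariants of geometric monodromy on $\cV^{\otimes n}$, twisted by $\Q_\lambda(-d)$. It surjects onto
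$$
\Q_\lambda[\pi_0(\cH_{\bar\F_q})]\otimes(\cV^{\otimes n})_{\Sp_{2g}}(-d).
$$
Over $\C$, the monodromy group of each component has finite index in $\Sp_{2g}(\Z)$, and so it is Zariski dense in $\Sp_{2g}$. Lemma~\ref{L:compare} then shows that the surjection is between spaces of equal dimension. Frobenius acts on $\cV$ as a symplectic similitude with multiplier $q$, so it acts on the $\Sp_{2g}$-coinvariants by $q^{n/2}$. (They vanish when $n$ is odd.) By Lemma~\ref{L:comp}, the term $i=0$ of \eqref{E:GL} is
$$
w\,q^{d+n/2}\,\Tr\bigl(\tau\mid(V^{\otimes n})_{\Sp_{2g}}\bigr)=w\,q^{d+n/2}\int_{\USp(2g)}\Tr(U^{k_1})\cdots\Tr(U^{k_r})\,dU.
$$
Diaconis and Shahshahani \cite{DS} showed that the integral equals $\E(Z_{k_1}\cdots Z_{k_r})$ once $g$ is large in terms of $n$. We conclude that
$$
\sum_{x\in\cM(\F_q)}\frac{|\Sur_c(\Pi,G)|\,t_{k_1}\cdots t_{k_r}}{|\Aut(x)|}=q^d\left(\frac{w}{z(c)}\,\E(Z_{k_1}\cdots Z_{k_r})+O(q^{-1/2})\right).
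$$
The special case of trivial $G$ and $n=0$ is
\begin{equation}\label{E:mass}
\sum_{x\in\cM(\F_q)}\frac1{|\Aut(x)|}=q^d\bigl(1+O(q^{-1/2})\bigr).
\end{equation}
Dividing by \eqref{E:mass} proves the theorem. \qed

\subsection{Proof of Theorem~\ref{T:dist}}
Consider a sequence with $g\to\infty$ and $q/g^2\to\infty$, and a group $G$ such that $(q,|G|)=1$ and $w=1$ along the sequence. Weight the law of $(t_1,\dots,t_k)$ by $z(c)|\Sur_c(\Pi,G)|$. By Theorem~\ref{T:mom}, all moments of the resulting measure on $\R^k$ converge to those of $(Z_1,\dots,Z_k)$. A normal law is determined by its moments, so the measure converges weakly. This applies in particular to trivial $G$. Hence for every nonempty open box $I$ we have $\Prob((t_1,\dots,t_k)\in I)\to\Prob((Z_1,\dots,Z_k)\in I)$, and
\begin{equation}\label{E:cond}
\E\bigl(|\Sur_c(\Pi,G)|\ \big|\ (t_1,\dots,t_k)\in I\bigr)\longrightarrow\prod_{i=1}^u\frac{|c_i|}{|G|}.
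\end{equation}

Now let $\ell\nmid q(q-1)$ and $u=1$. Condition on $(t_1,\dots,t_k)\in I$, and let $X=\Pic^0(C)_\ell$, pointed by the $\ell$-component of $P_1-P_0$. By \eqref{E:cond}, the expected number of pointed surjections from $X$ to any pointed $\ell$-group $(A,a)$ tends to $1/|A|$. Summing over $a$ gives $\E|\Sur(X,A)|\to1$.

It follows that the probability that $X$ surjects onto $A$ has limit superior at most $1/|\Aut(A)|$. Taking $A=(\Z/\ell)^r$ and $A=\Z/\ell^r$ with $r$ large, we see that the laws of the pointed groups are tight. Moreover $|\Sur(X,A)|^2\leq|\Hom(X,A^2)|$, and the right side has bounded expectation. So the moments pass to any subsequential limit, and every such limit has $(A,a)$-moment $1/|A|$ for all $(A,a)$. By \cite[Lemma 1.2]{Wood}, the only measure with these moments is $\mu$. \qed

\subsection{Corollaries}
In both corollaries, $g\to\infty$ and $q/g^2\to\infty$.

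\begin{corollary}\label{C:unpointed}
Choose $C\in\cM_g(\F_q)$ with probability proportional to $1/|\Aut(C)|$, and suppose $\ell\nmid q(q-1)$. Then the law of $\Pic^0(C)_\ell$ tends to $\mu_{CL}$. This remains true after conditioning $(t_1,\dots,t_k)$ to lie in a fixed nonempty open box.
\end{corollary}

\begin{proof}
The law of the curve underlying a random curve with two points has density proportional to $\#C(\F_q)(\#C(\F_q)-1)$. By the Weil bound this density is $1+O(g/\sqrt q)$, uniformly in $C$. Now apply Theorem~\ref{T:dist} and forget the element.
\end{proof}

For a set $L$ of primes, let $\Pi_u^L$ be the Galois group of the maximal unramified pro-$L$ extension of $\F_q(C)$ in which $P_0,\dots,P_u$ split completely. Liu and Wood \cite{LW} showed that the quotient of a free profinite group of rank $r$ by $r+u$ independent Haar random relations has a limit in distribution as $r\to\infty$. We use their topology on the set of profinite groups.

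\begin{corollary}\label{C:nonab}
Suppose that no prime of $L$ divides $q(q-1)$. Then $\Pi_u^L$ converges in distribution to the maximal pro-$L$ quotient of the Liu-Wood random group with parameter $u$. This remains true after conditioning $(t_1,\dots,t_k)$ to lie in a fixed nonempty open box.
\end{corollary}

\begin{proof}
Let $G$ be a finite $L$-group. By \eqref{E:cond} with every $c_i$ trivial, the expected number of surjections $\Pi_u^L\to G$ tends to $|G|^{-u}$. For the group with $r$ generators and $r+u$ random relations, this expectation is $|G|^{-r-u}$ times the number of generating $r$-tuples of $G$, which has the same limit. We now use a theorem of Sawin and Wood \cite{SW}: if two sequences of random finitely generated profinite groups have the same limiting $G$-moments for all finite $G$, and these limits are bounded by a fixed power of $|G|$, then the two sequences have the same limit in distribution.
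\end{proof}

\section{Abelian moments}\label{S:ab}

In this section $G=A$ is abelian, and we prove Theorem~\ref{T:ab}. Let $W^0_{g,b}$ be the invariant complement of the fixed vectors in $W_{g,b}$.

\begin{lemma}\label{L:vanish}
We have $H^i(\Gamma_g^b,W^0_{g,b}\otimes V^{\otimes n})=0$ for $i\leq g/\kappa-n-2$.
\end{lemma}

\begin{proof}
We have $\cT(S)=H^1(S,\partial S;A)=H_1(S,A)$. So the action on $W_{g,b}$ factors through the action on $H_1(S_{g,b},\Z/|A|)$, whose kernel is the level $|A|$ subgroup. Putman \cite[Theorem A]{Put2} proved that the inclusion of this subgroup in $\Gamma_{g,b}$ is an isomorphism on $H_j(-,\Q)$ when $g$ is large in terms of $j$. By transfer, $H_j(\Gamma_{g,b},W^0_{g,b})=0$ for such $g$.

In every genus,
$$
\dim H_j(\Gamma_{g,b},W_{g,b}^0)=\dim H_j(\Gamma_{g,b},W_{g,b})-\dim H_0(\Gamma_{g,b},W_{g,b})\cdot\dim H_j(\Gamma_{g,b},\Q).
$$
By Proposition~\ref{P:stab}, applied to $A$ and to the trivial group, the right side is constant for $g\geq\kappa(j+2)$. It is therefore zero throughout that range. This holds for every $b$, and $W^0_{g,b}$ is self-dual and is a summand of $W^0_{g,b'}$ for $b'\geq b$. Lemma~\ref{L:tensor} now gives the result.
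\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ab}]
We keep the notation of the proof of Theorem~\ref{T:mom}, and again take $f$ to be a monomial. On $\cM_{\F_q}$, write $\cW=\cW^1\oplus\cW^0$, where $\cW^1$ is the largest geometrically constant subsheaf. Its stalk is $\Q_\lambda[\pi_0(\cH_{\bar\F_q})]$. So Lemmas~\ref{L:trace} and~\ref{L:comp} give
$$
\Tr(\gamma F\mid\cW^0_x)=|A|^u\,|\Sur_c(\Pi,A)|-w.
$$

Let $i\leq g/\kappa-n-2$. By Lemma~\ref{L:vanish}, and by Lemma~\ref{L:compare} for $A$ and for the trivial group,
$$
\dim H_c^{2d-i}(\cM_{\bar\F_q},\cW\otimes\cV^{\otimes n})=|\!\wedge^2\!A|\cdot\dim H_c^{2d-i}(\cM_{\bar\F_q},\cV^{\otimes n}).
$$
The summand $\cW^1$ accounts for all of this, so $H_c^{2d-i}(\cM_{\bar\F_q},\cW^0\otimes\cV^{\otimes n})=0$.

Apply the trace formula to $\cW^0\otimes\cV^{\otimes n}$ and divide by \eqref{E:mass}. For large $g$, the quantity in the theorem is at most a constant times
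$$
\sum_{g/(2\kappa)\leq i\leq2d}D^{i+1}\,i!\,q^{-i/2}\leq D\sum_{i\geq g/(2\kappa)}\left(\frac{2dD}{\sqrt q}\right)^i\leq2D\left(\frac{4d^2D^2}{q}\right)^{g/(4\kappa)}.
$$
Since $d=O(g)$, the theorem follows on enlarging $B$.
\end{proof}

\section{Consequences and limitations}\label{S:cons}

Wood \cite[Section 7]{Wood} predicted that the average of $\#\Jac(C)[\ell^r](\F_q)$ over hyperelliptic curves is $r+1$, however many points the curves are required to have. For the family of all curves we obtain the following. For any integer $m$,
$$
\#\Jac(C)[m](\F_q)=\sum_{e\mid m}|\Sur(\Pic^0(C),\Z/e)|,
$$
and cyclic groups have trivial $H_2$. Let $g\to\infty$ and $q/g^2\to\infty$ with $(q,m)=1$. By \eqref{E:cond} and the density comparison in Corollary~\ref{C:unpointed}, the average of $\#\Jac(C)[m](\F_q)$ over $\cM_g(\F_q)$ tends to the number of divisors of $m$. The limit is unchanged if we restrict to curves with, for example, between $q+100\sqrt q$ and $q+101\sqrt q$ points. Here $m$ may be even, and may share factors with $q-1$. For hyperelliptic curves the statement fails at $m=2$, by genus theory.

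We expect the condition on $q$ to be unnecessary for the distribution of $\Pic^0(C)_\ell$, but removing it will require a different idea. By \cite{HZ}, the total Betti number of $\cM_g$ is at least $g^{(2-o(1))g}$, and every eigenvalue of Frobenius on its compactly supported cohomology has absolute value at least $1$. The main term has size $q^{3g-3}$. So no argument that estimates the eigenvalues one at a time can succeed for $q<g^{2/3-\epsilon}$, and the case of fixed $q$ needs cancellation among them.

\end{document}
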